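# Irreducibility of the Jimbo–Miwa–Ueno Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The isomonodromy equations of Jimbo, Miwa and Ueno are Hamiltonian systems on moduli spaces of meromorphic connections on the trivial bundle over the Riemann sphere. In dimension two they give the Painlevé equations II–VI. We prove that all the nontrivial systems of higher dimension are irreducible, in every rank, for all pole orders and for all values of the exponents. More precisely, their Malgrange pseudogroup is the full symplectic pseudogroup. Hence a generic solution cannot be obtained from linear equations, abelian functions and equations of lower order, and pairwise independent generic solutions are independent. The proof identifies a formal completion of the equations with the Gauss–Manin connection on the universal vector extension of the Jacobian of the spectral curve.

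*2020 Mathematics Subject Classification:* 34M55; 34M56; 12H05; 14H70; 53D30

## 1 Introduction

The equations studied in this article depend on

- an integer $n\ge2$, the *rank*;
- positive integers $\mathbf d=(d_1,\dots,d_m)$ with sum $d$, the *pole orders*;
- diagonal $n\times n$ matrices $\theta=(\theta_1,\dots,\theta_m)$ with $\sum\operatorname{tr}\theta_i=0$, the *exponents*.

Consider linear systems $\mathrm du/\mathrm dz=A(z)u$ on $\mathbb P^1$ with these invariants, whose leading coefficients at the multiple poles have distinct eigenvalues. The positions of the poles and the irregular parts form a space $T$ of *times*. For fixed $\tau\in T$, the irreducible systems form a symplectic manifold $\mathcal N_\tau$ of dimension
$$2g=(n-1)(nd-2n-2).$$
The Jimbo–Miwa–Ueno (JMU) equations [18] describe how to vary $\tau$ without changing the monodromy and the Stokes data. They define an algebraic symplectic connection on the family $\mathcal N\to T$. The table lists some familiar cases.

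| Rank | Pole orders | Equations |
|---|---|---|
| $2$ | $d=4$ | Painlevé II–VI |
| $2$ | $1+\dots+1$ | Garnier systems |
| $2$ | some $d_i>1$ | unramified degenerate Garnier systems |
| $n$ | $1+\dots+1$ | Schlesinger systems |

In order to understand the Weyl group symmetries of the Painlevé equations, Yamakawa [31] introduced quiver varieties with multiplicities and showed that they include the spaces $\mathcal N_\tau$ of rank two. Hausel, Wong and Wyss [15] extended this description to higher rank. The equations with $g\ge2$ on these varieties are commonly regarded as higher Painlevé equations.

Painlevé's purpose, however, was to find new functions, and symmetry does not decide whether an equation defines any. This is the problem of *irreducibility*. In dimension two it was solved by Nishioka [25], Umemura [28], and others (see [29, 30]). A stronger form of the problem asks for Malgrange's pseudogroup [22], the nonlinear analogue of the differential Galois group. Casale [8] computed it for $P_{\rm I}$, Cantat and Loray [7] for $P_{\rm VI}$, and Casale and Davy [9] for all Painlevé equations with general parameters. Algebraic relations between solutions were studied by Nagloo and Pillay [24]. In higher dimension there are density theorems for isomonodromic dynamics, such as [19], but we know of no earlier determination of the pseudogroup.

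If $\mathbf d=(1,1,1)$, the equations are trivial, because three points of $\mathbb P^1$ have no moduli. We therefore assume throughout that
$$g\ge2,\qquad \mathbf d\ne(1,1,1).\tag{1.1}$$
Let $\mathcal P_N\to\mathcal N$ be the bundle of $N$-jets of Darboux charts on the fibres $\mathcal N_\tau$. The JMU equations prolong to it. Our main result is the following.

**Theorem 1.1** (see Section 4). *For every $\theta$ and every $N$, the prolonged JMU equations on $\mathcal P_N$ have no nonconstant rational first integral. In other words, their Malgrange pseudogroup induces the full symplectic pseudogroup on the fibres.*

For $P_{\rm VI}$ this statement fails at Picard's parameters [7]. The theorem shows that there are no such exceptional parameters in higher dimension.

Let $K=\mathbb C(T)$, with the partial derivatives in the times. A solution $x$ with coordinates in a differential field over $K$ is called *generic* if $\operatorname{trdeg}_KK(x)=2g$. By Theorem 1.1 and [6], the solution with a very general initial condition is generic.

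**Theorem 1.2** (see Section 5). *Let $x,x_1,\dots,x_k$ be generic solutions in a common differential field.*

(i) *For any differential subfield $F\supset K$, the transcendence degree of $F(x)$ over $F$ is $0$ or $2g$.*

(ii) *Let $K=F_0\subset\dots\subset F_l$ be a tower of differential fields in which every step is strongly normal or has transcendence degree less than $2g$. Then $x$ is not algebraic over $F_l$.*

(iii) *If $x_1,\dots,x_k$ are pairwise algebraically independent over $K$, then they are algebraically independent over $K$.*

Strongly normal extensions include those generated by solutions of linear equations and by abelian functions. Thus (ii) is irreducibility in the sense of Nishioka and Umemura, with all equations of order less than $2g$ allowed.

The proof uses the degeneration of connections to Higgs bundles, which goes back to Garnier [14]. In the limit, the flows become linear on Jacobians of spectral curves (compare [10]). The limit is integrable, so by itself it cannot prove irreducibility. We therefore blow up one Jacobian in the degenerating family. The exceptional divisor is the universal vector extension of that Jacobian, an observation close to Arinkin's description of connections with a small parameter [3]. This group has no deformations, and its only vector fields are translations. It follows that, *to all orders in the small parameter*, the JMU equations are the Gauss–Manin connection plus a translation (Theorem 3.4).

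The monodromy of the spectral curves then leaves only one possible invariant besides the symplectic form, namely an affine connection. We exclude it by studying nodal spectral curves.

## 2 Preliminaries

### 2.1 Isomonodromy equations

Let $T$ be the variety of tuples $\tau=(t_i,\Lambda_{i,k})$, $1\le i\le m$, $2\le k\le d_i$. Here the $t_i\in\mathbb C$ are distinct, the $\Lambda_{i,k}$ are diagonal matrices, and $\Lambda_{i,d_i}$ has distinct eigenvalues if $d_i\ge2$. We introduce the parameter $\hbar\in\mathbb C$ from the start. Put $z_i=z-t_i$ and
$$\Lambda_i=\sum_{k=2}^{d_i}\Lambda_{i,k}z_i^{-k}+\hbar\theta_iz_i^{-1}.$$
If $d_i\ge2$, let $\mathcal O_i(\tau,\hbar)$ be the coadjoint orbit of $\Lambda_i$ under $\mathrm{GL}_n(\mathbb C[z_i]/z_i^{d_i})$. If $d_i=1$, let it consist of all $C/z_i$, where $C$ has a cyclic vector and the same characteristic polynomial as $\hbar\theta_i$. These orbits have dimension $d_in(n-1)$ and form a smooth family over the space of all $(\tau,\hbar,\theta)$.

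Let $\xi$ be a tangent vector to $T$, and let $A$ be a matrix Laurent series in $z_i$ with polar part in $\mathcal O_i(\tau,\hbar)$. If $d_i\ge2$, there is $G\in\mathrm{GL}_n(\mathbb C[[z_i]])$ such that $G^{-1}AG-\hbar G^{-1}G'$ is diagonal with polar part $\Lambda_i$. It is unique up to a diagonal factor on the right. The usual recursion for $G$ divides only by differences of the leading eigenvalues, so this holds in families and also at $\hbar=0$. Define
$$\Omega_i=\begin{cases}G\,(\xi Q_i)\,G^{-1}&(d_i\ge2),\\-\xi(t_i)\,A&(d_i=1),\end{cases}\tag{2.1}$$
where $Q_i$ is the termwise primitive of $\Lambda_i$, and $\xi$ acts with $z$ fixed.

Now put $\hbar=1$. Let $\mathcal N_\tau$ be the space of irreducible systems $A=\sum A_i$, with $A_i\in\mathcal O_i(\tau,1)$ and $\sum\operatorname{res}A_i=0$, modulo $\mathrm{GL}_n$. It is a smooth symplectic quotient, and it is connected by Hiroe [16]. The *JMU equations* are
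$$\xi A=\partial_z\Omega+[\Omega,A],\qquad\Omega=\sum_i(\text{polar part of }\Omega_i).\tag{2.2}$$
They are integrable [18] and preserve the symplectic form $\omega$ of the fibres [5]. These references assume non-resonance at the simple poles. Both assertions are algebraic identities on a family smooth over the space of exponents, so they hold for all $\theta$.

### 2.2 Differential invariants

The bundle $\mathcal P_N$ is principal under the group $\mathsf G_N$ of $N$-jets of symplectomorphisms of $(\mathbb C^{2g},0)$. This group is connected, and
$$\operatorname{Lie}\mathsf G_N=S^2\oplus S^3\oplus\dots\oplus S^{N+1},$$
where $S^k$ is the space of homogeneous Hamiltonians of degree $k$. Each $S^k$ is irreducible under $\mathsf G_1=\mathrm{Sp}_{2g}$.

First integrals will be rational unless stated otherwise. Suppose that all first integrals on $\mathcal N$ are constant. Then Picard–Vessiot theory [26, Chapter 1 and Appendix D] applies to $\mathcal P_N$ over the differential field $\mathbb C(\mathcal N)$. It gives Galois groups $\mathsf H_N\subset\mathsf G_N$ with the following properties:

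- $\mathsf H_N$ maps onto $\mathsf H_{N-1}$;
- $\mathcal P_N/\mathsf H_N$ has a horizontal rational section;
- $\mathsf H_N=\mathsf G_N$ if and only if all first integrals on $\mathcal P_N$ are constant, and in that case no proper invariant closed subset of $\mathcal P_N$ dominates $\mathcal N$.

By an *invariant connection* we mean a rational affine connection on the fibres of $\mathcal N\to T$ which is preserved by the flows (2.2). The next lemma is a standard case of the Lie–Cartan classification.

**Lemma 2.1.** *If all first integrals on $\mathcal P_1$ are constant and there is no invariant connection, then $\mathsf H_N=\mathsf G_N$ for all $N$.*

*Proof.* We have $\mathsf H_1=\mathrm{Sp}_{2g}$, so $\mathsf H_2\cap S^3$ is $0$ or $S^3$. In the first case $\mathsf H_2$ is a Levi subgroup, hence conjugate to the linear group $\mathrm{Sp}_{2g}$. A horizontal section of $\mathcal P_2/\mathrm{Sp}_{2g}$ is an invariant connection, so this case does not occur. Thus $\mathsf H_2=\mathsf G_2$.

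Since $\{S^3,S^k\}=S^{k+1}$, the abelianization of the unipotent radical of $\mathsf G_N$ is $S^3$. A subgroup of this radical which maps onto $S^3$ is therefore the whole radical. ∎

Let $\mathrm{Arc}_N$ be the space of $N$-jets of parametrized arcs with nonzero velocity in the fibres $\mathcal N_\tau$. Its dimension is $\dim\mathcal N+2gN$.

**Lemma 2.2.** *If $\mathsf H_N=\mathsf G_N$, then no proper invariant closed subset of $\mathrm{Arc}_N$ dominates $\mathcal N$.*

*Proof.* Every immersed arc is locally the first axis of a Darboux chart. Hence there is a surjection $\mathcal P_N\to\mathrm{Arc}_N$ compatible with the flows. ∎

## 3 Abelianization

### 3.1 Spectral curves

Put $q=\prod z_i^{d_i}$ and $\ell=d-2$. For $\tau\in T$, let $B_\tau$ be the set of polynomials
$$\chi=Y^n+a_1(z)Y^{n-1}+\dots+a_n(z),\qquad\deg a_k\le k\ell,$$
such that $\chi\equiv\det(Y-q\Lambda_i|_{\hbar=0})\bmod z_i^{d_i}$ for all $i$. It is an affine space under $q\mathcal R$, where
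$$\mathcal R=\operatorname{span}\{z^aY^j\mid a+\ell j\le(n-1)\ell-2\},\qquad\dim\mathcal R=g.$$
These spaces form an affine bundle $B\to T$.

A point $b\in B$ defines a curve $\Sigma_b=\{\chi=0\}$ of arithmetic genus $g$ in the total space of $\mathcal O(\ell)$. Put $y=Y/q$. By adjunction, the map
$$\delta\chi=qR\longmapsto R\,\mathrm dz/\chi_Y=-\delta y\,\mathrm dz\tag{3.1}$$
identifies $T_bB_\tau$ with $\mathcal F_b=H^0(\Sigma_b,\omega_{\Sigma_b})$, even when $\Sigma_b$ is singular. We use this identification throughout.

Let $B^{\rm sm}$ be the locus of smooth curves. On it we have the bundle $\mathcal H_b=H^1_{\rm dR}(\Sigma_b)\supset\mathcal F_b$, with the Gauss–Manin connection $\nabla^{\rm GM}$, and $\mathcal H_b/\mathcal F_b=H^1(\Sigma_b,\mathcal O)=\mathcal F_b^*$. We prove the following in Appendix A.

**Lemma 3.1.** *Let $\tau\in T$.*

(i) *The set $B^{\rm sm}_\tau$ is nonempty, and the monodromy group of $\mathcal H$ on it is Zariski dense in $\mathrm{Sp}_{2g}$.*

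(ii) *Unless $n=2$ and $\mathbf d=(1,1,1,1,1)$, there is an irreducible hypersurface $\Delta\subset B_\tau$ whose general member is an integral curve with a single singular point. This point is a node and does not lie above a pole.*

By (i), the Jacobian of the generic spectral curve is geometrically simple.

### 3.2 Connections with a small parameter

An *$\hbar$-connection of type $\tau$* is a bundle $E$ of rank $n$ and degree $0$ on $\mathbb P^1$ together with a map
$$\nabla\colon E\to E\otimes\Omega^1\bigl(\textstyle\sum d_it_i\bigr),\qquad\nabla(fs)=f\nabla s+\hbar s\otimes\mathrm df.$$
We require that near $t_i$ it has the form $\hbar\,\mathrm d-A\,\mathrm dz$, with the polar part of $A$ in $\mathcal O_i(\tau,\hbar)$. It is *stable* if all nonzero proper invariant subbundles have negative degree.

The conditions on the polar parts are locally closed. Hence, by Simpson [27, Theorem 4.7], the stable objects have a quasi-projective moduli scheme over $T\times\mathbb A^1$, with universal families étale locally. (See [17] for a parabolic version.)

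This scheme is smooth over $T\times\mathbb A^1$. Indeed, infinitesimal liftings exist locally on $\mathbb P^1$, because the orbits form a smooth family. The obstruction to gluing them lies in $\mathbb H^2$ of the complex $\mathcal End\,E\to\mathcal C$, where $\mathcal C$ is the sheaf of $\mathcal End\,E$-valued forms whose polar parts are tangent to the orbits. By Serre duality this group is dual to the space of horizontal endomorphisms, which are scalars. So the trace identifies the obstruction with that for $\det E$, and the latter vanishes because $\sum\operatorname{tr}\theta_i=0$.

At $\hbar=0$, the polynomial $\det(Y-qA)$ defines a map $h$ to $B$. We discard from the fibre $\hbar=0$ the closed set on which the spectral curve is not integral or is singular above a pole. By [4], what remains is the relative compactified Jacobian $\mathcal X_0$ of the spectral curves. Its fibres $J_b=h^{-1}(b)$ are irreducible [1].

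Let $\mathcal X$ be the connected component containing $\mathcal X_0$. The direct image of a general line bundle in $J_b$ is trivial. So $\nabla\mapsto\hbar^{-1}\nabla$ identifies a dense open subset of $\mathcal X$ with $\mathcal N\times\mathbb C^\times$. On the times, this map divides each $\Lambda_{i,k}$ by $\hbar$.

**Lemma 3.2.** *For each vector field $\xi$ on $T$ there is a regular vector field $\hat\xi$ on $\mathcal X$, lying over $\hbar\xi$ and depending $\mathcal O_T$-linearly on $\xi$, such that:*

(i) *for $\hbar\ne0$, the fields $\hat\xi$ define the JMU equations;*

(ii) *for $b\in B^{\rm sm}$, the field $\hat\xi$ is tangent to $J_b$, and is the translation field given by a class $\bar w(\xi)\in H^1(\Sigma_b,\mathcal O)$;*

(iii) *$\bar w(\xi)\ne0$ for some $\xi$.*

*Proof.* Over the dual numbers, reglue $E$ near each $t_i$ by $1+\varepsilon\Omega_i$, leaving $\nabla$ unchanged away from the poles. The result depends only on the polar part of $\Omega_i$. The local matrix becomes
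$$A+\varepsilon(\hbar\,\partial_z\Omega_i+[\Omega_i,A]).$$
For $d_i\ge2$ this adds $\varepsilon\hbar\,\xi\Lambda_i$ in the diagonal frame. For $d_i=1$ it equals $A(z-\varepsilon\hbar\,\xi(t_i))$. So we obtain an object of type $\tau+\varepsilon\hbar\xi$. The construction works in families and defines $\hat\xi$. On the trivial bundle it gives (2.2), which proves (i).

At $\hbar=0$, the matrix $\Omega_i$ commutes with $A$. It acts on the line bundle on $\Sigma_b$ by Laurent series at the points above $t_i$. The polar parts of these series do not depend on the line bundle, and they define $\bar w(\xi)$. This proves (ii).

If some $d_i\ge2$, let $\xi$ be the derivative with respect to one entry of $\Lambda_{i,2}$. Then $\bar w(\xi)$ is represented by a single simple pole, and is nonzero since $g>0$. Otherwise $m\ge4$, and we take $\xi=\partial/\partial t_1$. Up to sign, the pairing of $\bar w(\xi)$ with the form (3.1) for $R=Y^{n-2}$ is
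$$\tfrac12\,\delta\operatorname*{res}_{t_1}\operatorname{tr}A^2\,\mathrm dz=-\operatorname*{res}_{t_1}\mathrm dz/q\ne0.$$
This proves (iii). ∎

### 3.3 Normal form

Let $b\in B_\tau^{\rm sm}$, and let $\mathcal X_\tau\to\mathbb A^1$ be the part of $\mathcal X$ over $\tau$. Define
$$\mathcal E_b=\{(x,v)\mid x\in J_b,\ v\in T_x\mathcal X_\tau/T_xJ_b,\ \mathrm d\hbar(v)=1\}.$$
This is a torsor over $J_b$ under $T_bB_\tau=\mathcal F_b$.

Let $\mathcal G_b$ be the group of line bundles with holomorphic connection on $\Sigma_b$. It is the universal vector extension of the Jacobian, and its Lie algebra is $\mathcal H_b$.

**Lemma 3.3.** *The space $\mathcal E_b$ is principal homogeneous under $\mathcal G_b$, compatibly with the action of $\mathcal F_b$ and the map to $J_b$. The pullback of its class by an Abel map $\Sigma_b\to J_b$, $p\mapsto L_0(-p)$, is the Serre duality tensor in $H^1(\Sigma_b,\mathcal O)\otimes\mathcal F_b$, up to a universal nonzero constant.*

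*Proof.* Let $x$ correspond to the line bundle $L$. A vector $v$ gives an $\hbar$-connection modulo $\hbar^2$. Away from the poles and branch points, write it as $\hbar\,\mathrm d-(A_0+\hbar A_1)\mathrm dz$ with $A_0$ diagonal.

The diagonal part of $A_1$ does not depend on how the eigenframe is lifted modulo $\hbar^2$. Under a rescaling of the eigenframe it transforms as a connection. Hence $\mathrm d-\operatorname{diag}(A_1)\mathrm dz$ defines a meromorphic connection $\nabla_L$ on $L$, depending algebraically on $(x,v)$.

Adding to $v$ a vector tangent to $\mathcal X_0$ changes $\nabla_L$ by the holomorphic form (3.1). Thus $\nabla_L$ depends only on the point of $\mathcal E_b$, and its polar parts depend only on $x$. They are regular functions on the projective variety $J_b$, so they are constant. Therefore $\mathcal E_b$ is the space of pairs $(L,\nabla_L)$ with prescribed polar parts. The group $\mathcal G_b$ acts on it simply transitively by tensor product.

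The pulled-back class is the component in $H^1(\mathcal O)\otimes H^0(\omega)$ of the Atiyah class of $\mathcal O(-\text{diagonal})$ on $\Sigma_b\times\Sigma_b$. This component of the class of the diagonal is the duality tensor. ∎

The construction works in families. Choose a connected affine variety $S$, étale over $B^{\rm sm}$, over which $\mathcal E$ has a section. Then $\mathcal E\simeq\mathcal G$ over $S$.

For a section $e$ of $\mathcal H$, let $V_e$ be the corresponding translation field on $\mathcal G$. We use two known facts.

- The group $\mathcal G\to S$ carries an algebraic connection, also denoted by $\nabla^{\rm GM}$, such that $[\nabla^{\rm GM}_\xi,V_e]=V_{\nabla_\xi^{\rm GM}e}$ (see [23]). Analytically it expresses the local constancy of $H^1(\Sigma_b,\mathbb C^\times)$.
- By Laumon [21, Théorème 2.4.1] and Coleman [11],
$$H^0(\mathcal G,\mathcal O)=\mathcal O(S),\qquad H^1(\mathcal G,\mathcal O)=0.\tag{3.2}$$

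Blow up $\mathcal X\times_TS$ along $\{(x,b)\mid\hbar=0,\ h(x)=b\}$, and remove the strict transform of $\{\hbar=0\}$. Call the result $\mathcal Y$.

To describe it locally, choose coordinates $b_1,\dots,b_g$ on the fibres of $B\to T$. Extend the functions $b_j\circ h$ to functions $h_j$ on $\mathcal X$, and complete them to coordinates $(\tau,\hbar,h_j,u_j)$. Then $\mathcal Y$ has coordinates
$$\tau,\quad b_j,\quad\hbar,\quad\beta_j=(h_j-b_j)/\hbar,\quad u_j.\tag{3.3}$$
So $\mathcal Y$ is smooth over $S\times\mathbb A^1$, and its fibre at $\hbar=0$ is $\mathcal E\simeq\mathcal G$.

A vector field $\xi$ on $S$ gives a field $\hat\xi$ on $\mathcal X\times_TS$. It acts on $S$ by $\hbar\xi$, and on $\mathcal X$ as in Lemma 3.2, through the projection of $\xi$ to $T$. Since $\hat\xi(h_j-b_j)$ is divisible by $\hbar$, this field is regular on $\mathcal Y$.

**Theorem 3.4.** *The completion of $\mathcal Y$ along $\hbar=0$ is isomorphic to $\mathcal G\times\operatorname{Spf}\mathbb C[[\hbar]]$ over $S\times\operatorname{Spf}\mathbb C[[\hbar]]$. Under this isomorphism,*
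$$\hat\xi=V_{w(\xi)}+\hbar\nabla^{\rm GM}_\xi,\qquad w(\xi)=w_0(\xi)+\hbar w_1(\xi)+\cdots\in H^0(S,\mathcal H)[[\hbar]].\tag{3.4}$$
*At the geometric generic point of $S$, the vectors $w_0(\xi)$ are not all tangent to a proper algebraic subgroup of $\mathcal G$.*

*Proof.* The relative tangent bundle $T_{\mathcal G/S}$ is the pullback of $\mathcal H$. The successive obstructions to trivializing the completion lie in $H^1(\mathcal G,T_{\mathcal G/S})$, which vanishes by (3.2). The field $\hat\xi-\hbar\nabla^{\rm GM}_\xi$ is then a regular vertical field. By (3.2) again, its coefficients are translation fields.

If $\xi$ is tangent to $B_\tau$, then $\hat\xi\beta_j=-\xi(b_j)$ and $\hat\xi u_j=0$. So $w_0(\xi)=-\xi$, and these vectors span $\mathcal F$. For general $\xi$ we have $w_0(\xi)\equiv\bar w(\xi)\bmod\mathcal F$. The last assertion now follows from Lemma 3.2(iii) and the simplicity of the generic Jacobian. ∎

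## 4 Proof of the main theorem

### 4.1 The variational equation

Let $\mathrm{Fr}(\mathcal H)$ be the bundle of all linear frames of $\mathcal H$. The frame bundle of $T_{\mathcal G/S}$ is $\mathcal G\times_S\mathrm{Fr}(\mathcal H)$. The fields (3.4) prolong to it by the same formula, with translations acting on the first factor only.

**Lemma 4.1.** *Let $f=\sum_{k\ge k_0}f_k\hbar^k$ be a series of rational functions on $\mathcal G\times_S\mathrm{Fr}(\mathcal H)$ which is annihilated by all $\hat\xi$. Then each $f_k$ is a horizontal function on $\mathrm{Fr}(\mathcal H)$, and is invariant under $\mathrm{Sp}(\mathcal H)$.*

*Proof.* We first make two observations about a rational function $\varphi$ on the generic fibre of $\mathcal G$, over any extension of the base field.

If all $V_{w_0(\xi)}\varphi$ vanish, then $\varphi$ is constant. Indeed, its stabilizer under translation is an algebraic subgroup to which all $w_0(\xi)$ are tangent.

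The same conclusion holds if the $V_{w_0(\xi)}\varphi$ are merely constant. In that case the first observation applies to every $V_e\varphi$, because $\mathcal G$ is commutative. So $\mathrm d\varphi$ is regular. Hence $\varphi$ is regular, and it is constant by (3.2).

The lowest order of $\hat\xi f=0$ now shows that $f_{k_0}$ is constant along $\mathcal G$. The next order reads
$$V_{w_0(\xi)}f_{k_0+1}=-\nabla^{\rm GM}_\xi f_{k_0}.$$
The right side is constant along $\mathcal G$, so both sides vanish. Thus $f_{k_0}$ is horizontal. We subtract $f_{k_0}\hbar^{k_0}$ and repeat.

A horizontal rational function on $\mathrm{Fr}(\mathcal H)$ is invariant under monodromy. The monodromy group over $S$ has finite index in that over $B^{\rm sm}$, so it is Zariski dense in $\mathrm{Sp}_{2g}$ by Lemma 3.1. ∎

**Proposition 4.2.** *All first integrals on $\mathcal P_1$ are constant.*

*Proof.* Let $\mathrm{Fr}(\mathcal N)$ be the bundle of all linear frames tangent to the fibres $\mathcal N_\tau$, and put $r=\dim\mathrm{GL}_{2g}-\dim\mathrm{Sp}_{2g}$. Pull back the first integrals on $\mathrm{Fr}(\mathcal N)$ to the frame bundle of $\mathcal Y$, and expand them in $\hbar$.

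By Lemma 4.1 they are annihilated by translations, by the fields $\nabla^{\rm GM}_\xi$, and by $\mathfrak{sp}(\mathcal H)$. These directions span a subspace of codimension $r$ in $\ker\mathrm d\hbar$. For fixed $\hbar\ne0$, the map from $\mathcal Y$ to $\mathcal N$ is dominant. Hence $\mathrm{Fr}(\mathcal N)$ has at most $r$ algebraically independent first integrals.

The Gram matrix of $\omega$ already supplies $r$ of them. Moreover, $\mathrm{Fr}(\mathcal N)$ is birational, compatibly with the flows, to the product of $\mathcal P_1$ and the space of Gram matrices. A nonconstant first integral on $\mathcal P_1$ would therefore give one too many. ∎

### 4.2 Invariant connections

Define the Kodaira–Spencer pairing
$$\kappa\colon T_bB_\tau\otimes\mathcal F_b\to H^1(\Sigma_b,\mathcal O),\qquad\kappa(\xi,e)=\nabla^{\rm GM}_\xi e\bmod\mathcal F.$$
Under (3.1) it is the cubic of Donagi and Markman [13]. We regard its values as translation fields on $J_b$.

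**Lemma 4.3.** *Let $\Gamma$ be an invariant connection, transported to the fibres of $\mathcal X\to T\times\mathbb A^1$. Then $\hbar\Gamma$ has no pole along $\mathcal X_0$, and its restriction to $\mathcal X_0$ is the tensor*
$$(v,v')\longmapsto\kappa(h_*v,h_*v').\tag{4.1}$$

*Proof.* On the completion of $\mathcal Y$, let $\Gamma^0$ be the connection for which all $V_e$ are parallel. It is invariant by (3.4). So the components of the tensor $\Gamma-\Gamma^0$, viewed as functions of a frame, satisfy the hypothesis of Lemma 4.1. They are therefore invariant under $-1\in\mathrm{Sp}(\mathcal H)$. But the tensor has three indices, so they are odd. Hence $\Gamma=\Gamma^0$.

We may thus regard $V_e$ as a family of $\Gamma$-parallel fields on the fibres of $\mathcal X$, with parameter $b$. For $\xi$ tangent to $B_\tau$, differentiation with respect to this parameter is $\hbar^{-1}\hat\xi$. By (3.4) it sends $V_e$ to $V_{\nabla^{\rm GM}_\xi e}$.

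Work in the coordinates (3.3) near a general point of $\mathcal X_0$. Let $U_e$ be the formal vector field on $\mathcal X$ obtained from $V_e$ by putting $b_j=h_j$, that is, $\beta=0$. The chain rule gives
$$\Gamma_vU_e=\sum_jv(h_j)\,U_{\nabla^{\rm GM}_{\partial/\partial b_j}e}.\tag{4.2}$$

Since $\partial/\partial\beta_j=\hbar\,\partial/\partial h_j$, the field $U_e$ is regular, and modulo $\hbar$ it is translation by $e\bmod\mathcal F$. If $e=\partial/\partial b_j\in\mathcal F$, then $V_e\equiv\partial/\partial\beta_j\bmod\hbar$. In this case $U_e=\hbar v_j$, where $v_j$ is regular and $v_j(h_i)\equiv\delta_{ij}\bmod\hbar$.

The $v_j$, together with the $U_e$ for $e$ lifting a basis of $\mathcal H/\mathcal F$, form a regular frame. In this frame, (4.2) shows that $\hbar\Gamma$ is regular and reduces to (4.1). ∎

The next lemma says that the divisor of nodal fibres does not deform to $\hbar\ne0$.

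**Lemma 4.4.** *Let $\Delta\subset B_\tau$ be as in Lemma 3.1(ii). Let $Z$ be an effective divisor on $\mathcal X_\tau$ whose intersection with $\mathcal X_0$ does not dominate $B_\tau$. Then $Z$ does not contain $h^{-1}(\Delta)$.*

*Proof.* Take a small neighbourhood $W$ of a general point of $\Delta$, and a reduced equation $\phi$ for $\Delta$ in $W$. The fibres of $h$ are irreducible and generically reduced. Hence the restriction of $Z$ to $h^{-1}(W)$ is the divisor of $\phi^\mu$ for some $\mu\ge0$. We must show that $\mu=0$.

Choose local equations $s_\alpha$ for $Z$ which restrict to $\phi^\mu$ at $\hbar=0$. Then
$$s_\alpha/s_{\alpha'}=1+\hbar\eta_{\alpha\alpha'}+O(\hbar^2),$$
and $\eta$ is a cocycle of regular functions on $h^{-1}(W)$.

For $b\in W\setminus\Delta$, the formula $(x,v)\mapsto v(\log s_\alpha)$ defines local functions on $\mathcal E_b$. They are affine on the fibres of $\mathcal E_b\to J_b$, with linear part $\mu\,\mathrm d\phi/\phi\in\mathcal F_b^*$, and their differences are the $\eta_{\alpha\alpha'}$. So, up to sign, $\eta|_{J_b}$ is the contraction of the class of $\mathcal E_b$ with $\mu\,\mathrm d\phi/\phi$.

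Choose a line bundle $L_0$ of suitable degree on the family of spectral curves over $W$. The Abel map $p\mapsto L_0\otimes I_p$, where $I_p$ is the ideal of $p$, is a morphism from this family to $h^{-1}(W)$, also at the nodes [2]. The pullback of $\eta$ is therefore a regular section, over all of $W$, of the bundle with fibres
$$H^1(\Sigma_b,\mathcal O)=\mathcal F_b^*=T_b^*B_\tau.$$
By Lemma 3.3 it equals a nonzero constant times $\mu\,\mathrm d\phi/\phi$ outside $\Delta$. Hence $\mu=0$. ∎

**Proposition 4.5.** *There is no invariant connection.*

*Proof, except for $n=2$, $\mathbf d=(1,1,1,1,1)$.* Suppose that $\Gamma$ is one, and let $Z\subset\mathcal X$ be the polar divisor of $\hbar\Gamma$. By Lemma 4.3 it does not contain $\mathcal X_0$. It is preserved by the regular fields $\hat\xi$, because $\Gamma$ is. Thus $Z\cap\mathcal X_0$ is preserved by the translation fields $\bar w(\xi)$. These generate a Zariski dense subgroup of the generic Jacobian, so $Z\cap\mathcal X_0$ does not dominate $B$.

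Fix a general $\tau$. By Lemma 4.4, the tensor (4.1) is regular at a general point of $h^{-1}(\Delta)$. At such a point $h$ is smooth, and the tangent space to its fibre is $H^1(\Sigma_b,\mathcal O)$. Hence $\kappa$ is regular at a general point of $\Delta$.

On the other hand, the normalized differentials form a frame of $\mathcal F$ near that point. In this frame $\kappa$ is the derivative of the period matrix. The node is nonseparating, so one entry of the period matrix is a nonzero multiple of $\log\phi$ plus a holomorphic function. Thus $\kappa$ has a pole along $\Delta$, a contradiction. ∎

### 4.3 Five simple poles

In the remaining case we let two poles collide. We use the theorem of Cantat and Loray [7] that the conclusion of Theorem 1.1 holds for $P_{\rm VI}$ outside Picard's parameters. At those parameters, all four exponent differences lie in $\frac12\mathbb Z$.

We also need an elementary remark about a regular vector field on an irreducible variety $W$. Suppose that the trajectories through the points of a dense open subset have Zariski closures of dimension at most $c$. Then the same holds for all trajectories, and if $c<\dim W$ there is a nonconstant first integral.

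Indeed, take any $c+1$ functions on an affine chart. An algebraic relation of degree at most $D$ between them along a trajectory means that the Wronskian of their monomials of degree at most $D$ vanishes there. As $\mathbb C$ is uncountable, one of these Wronskians vanishes identically. This proves the first assertion. It also shows that the functions are algebraically dependent over the field of first integrals, which proves the second.

*Proof of Proposition 4.5 for $n=2$, $\mathbf d=(1,1,1,1,1)$.* Here $\mathcal N=T\times M$, where $M$ is the four-dimensional space of residues $(C_1,\dots,C_5)$. The Schlesinger field for $\partial/\partial t_1$ is regular whenever $t_1\ne t_2,\dots,t_5$, even if $t_4=t_5$. Prolong it to $N$-jets of arcs in $M$.

An invariant connection identifies a general such jet with its first $N$ covariant derivatives. Along a trajectory, these are constant linear combinations of a horizontal frame. So general trajectories have closures of dimension at most $1+4+16=21$. By the remark, all trajectories do.

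On $t_4=t_5$, the map $(C_j)\mapsto(C_1,C_2,C_3,C_4+C_5)$ takes our field to the Schlesinger field with four poles, which is $P_{\rm VI}$. A general matrix with the appropriate trace is a sum of elements of the fourth and fifth orbits. Hence this map dominates the family of phase spaces of $P_{\rm VI}$ in which the fourth exponent difference is free, and general arcs lift.

Thus, for a general value of that exponent difference, the general trajectories on $\mathrm{Arc}_N$ for $P_{\rm VI}$ have closures of dimension at most $21$. For large $N$ the remark gives a nonconstant first integral, which contradicts [7]. ∎

*Proof of Theorem 1.1.* Combine Propositions 4.2 and 4.5 with Lemma 2.1. ∎

## 5 Application

*Proof of Theorem 1.2.* (i) Suppose that $k=\operatorname{trdeg}_FF(x)$ satisfies $0<k<2g$. We may assume that $F$ is algebraically closed. Let $Z$ be the Zariski closure of $x$ over $F$ in an affine chart of $\mathcal N_K$.

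The ideal of $Z$ is stable under the derivations. Its field of definition $F'\supset K$ is finitely generated over $K$. It is also a differential field, as one sees by differentiating a reduced echelon basis of the ideal.

So $F'(x)$ is the function field of a variety $\mathcal Z$ over $T$, which carries flows and maps to $\mathcal N$ compatibly with them. This map is dominant because $x$ is generic. The inclusion $F'\subset F'(x)$ presents $\mathcal Z$ as a family of $k$-dimensional subvarieties of the fibres $\mathcal N_\tau$, and the flows permute the members of this family.

Consider the $N$-jets of arcs at general points of these subvarieties. Their closure is an invariant subvariety of $\mathrm{Arc}_N$ which dominates $\mathcal N$. Its dimension is at most $\dim\mathcal Z+kN$. For large $N$ this contradicts Lemma 2.2.

(ii) Suppose that $x$ is algebraic over $F_l$. By (i), there is a step $F\subset F'$ of the tower such that $x$ has transcendence degree $2g$ over $F$ and is algebraic over $F'$. This step has transcendence degree at least $2g$, so it is strongly normal.

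Take a copy $F''$ of $F'$ which is algebraically independent of $F'$ over $F$. Then $x$ still has transcendence degree $2g$ over $F''$. By strong normality [20, Chapter VI], $F'F''$ is generated over $F''$ by constants. Adjoining these one at a time lowers the transcendence degree of $x$ from $2g$ to $0$ in steps of at most one. This contradicts (i).

(iii) Suppose the contrary, and pass to a minimal dependent subfamily. Then $k\ge3$. Let $\mathcal Z$ be the Zariski closure of $(x_1,\dots,x_k)$ in the $k$-th fibre power of $\mathcal N\to T$. By (i) and minimality, each projection of $\mathcal Z$ which forgets one factor is dominant and generically finite.

Near a general point $p=(p_1,\dots,p_k)$ of $\mathcal Z$, fix the times and $p_4,\dots,p_k$. The relation then takes the form $p_1=\Phi(p_2,p_3)$, where both partial differentials of $\Phi$ are invertible. A nonzero tangent vector $u$ at $p_3$ defines a nonvanishing vector field near $p_1$: its value at $\Phi(p_2',p_3)$ is the derivative of $\Phi(p_2',\cdot)$ in the direction $u$.

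The $N$-jet of its integral curve through $p_1$ depends rationally on $(p,u)$, compatibly with the flows. We obtain an invariant subvariety of $\mathrm{Arc}_N$ which dominates $\mathcal N$ and has dimension at most $\dim\mathcal Z+2g$. For large $N$ this again contradicts Lemma 2.2. ∎

**Remark 5.1.** Theorem 1.2 concerns generic solutions. For particular exponents there are also algebraic and hypergeometric solutions, and we do not classify them. Nor do we treat ramified poles, or orbits smaller than those of Section 2.1.

## A Appendix on spectral curves

In this appendix we prove Lemma 3.1. Fix $\tau$, and let $U$ be the part of the total space of $\mathcal O(\ell)$ over $\mathbb P^1\setminus\{t_i\}$.

### A.1 The discriminant

Since $g\ge2$, the linear system $\mathcal R$ has no base points. It embeds the total space of $\mathcal O(\ell)$ if $n\ge3$, and it embeds $\mathbb P^1$ if $n=2$.

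Every spectral curve is smooth above a multiple pole. Above a simple pole it has the single point $(t_i,0)$, which is singular exactly on the hyperplane $\Pi_i=\{a_n'(t_i)=0\}\subset B_\tau$. By Bertini's theorem, the general spectral curve is smooth. It is connected because $\ell>0$.

For the same reason, the general member of $\Pi_i$ is singular only at $(t_i,0)$. The quadratic part of $\chi$ there is $cz_iY+c'z_i^2$, with an additional term $Y^2$ if $n=2$. We can vary $c$ freely if $n\ge3$, and $c'$ if $n=2$. So this singular point is a node.

For $n\ge3$, embed $U$ in $\mathbb P^g$ by $q\mathcal R$ and one fixed member $\chi_0$ of $B_\tau$. The curves which are singular in $U$ correspond to tangent hyperplanes. For $n=2$, put $f=a_1^2-4a_2$ and argue in the same way with the curve $\mathbb P^1\setminus\{t_i\}$, embedded by $q\mathcal R$ and one fixed $f_0$.

In both cases the dual variety is irreducible. If it is a hypersurface, denote its part in $B_\tau$ by $\Delta$. By biduality it is not a hyperplane, and its general member has exactly one singular point, a node in $U$.

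The group $\pi_1(B_\tau^{\rm sm})$ is generated by meridians of $\Delta$ and of the $\Pi_i$. By the Picard–Lefschetz formula, each acts by a positive power of the transvection along a vanishing cycle. In particular, the Zariski closure $\mathsf M$ of the monodromy group is connected.

We use the following criterion. Suppose that a set of vanishing cycles spans $\mathcal H_b$ and cannot be divided into two nonempty mutually orthogonal subsets. Then the corresponding operators $x\mapsto\langle x,\delta\rangle\delta$ act irreducibly, so they generate $\mathfrak{sp}_{2g}$ by [12, Weil I, Lemme 5.11]. Hence $\mathsf M=\mathrm{Sp}_{2g}$.

### A.2 The case $n\ge3$

Let $V$ be the span of all vanishing cycles of $\Delta$, with $V=0$ if the dual variety is not a hypersurface. The monodromy action on $V^\perp$ factors through $\pi_1(B_\tau\setminus\bigcup\Pi_i)$.

We have $Y\in\mathcal R$. For $\chi_0\in B_\tau^{\rm sm}$, the affine line $\{\chi_0+cqY\mid c\in\mathbb C\}$ avoids all $\Pi_i$. So the monodromy of this pencil fixes $V^\perp$ pointwise. The total space of the pencil is a rational surface. By the global invariant cycle theorem [12, Hodge II, Théorème 4.1.1], we obtain $V^\perp=0$.

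Thus $\Delta$ exists and its vanishing cycles span $\mathcal H_b$. They are conjugate up to sign, because $\Delta$ is irreducible. In particular they are nonzero, so the general member of $\Delta$ is integral. This proves (ii).

Divide these cycles into as many mutually orthogonal blocks as possible. The blocks span finitely many independent subspaces, and monodromy permutes them transitively. Since $\mathsf M$ is connected, there is only one block. The criterion gives (i).

### A.3 The case $n=2$

The spectral curve is a double cover of $\mathbb P^1$, branched at the $2g+2=2d-4$ roots of $f$. These are the simple poles together with at least one further root, since $d\ge5$. Call the further roots *moving*. Monodromy permutes them transitively, because their incidence variety is an affine bundle over $\mathbb P^1\setminus\{t_i\}$.

Each vanishing cycle joins two roots, and we regard it as an edge of a graph on the set of roots. A meridian of $\Pi_i$ does not permute the roots, so the edges coming from $\Delta$ connect all the moving roots. An edge coming from $\Pi_i$ joins $t_i$ to a moving root. Hence the graph is connected.

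The group $H_1(\Sigma_b,\mathbb F_2)$ consists of the even sets of roots modulo complements, and the intersection pairing is the parity of the intersection of sets. So the vanishing cycles span homology, and two cycles sharing exactly one root have odd intersection number. The criterion gives (i).

The dual of a curve is a hypersurface unless the curve is a line. Our curve is a line only if $g=2$ and $f_0\in q\mathcal R$. Since $f_0$ does not vanish at a multiple pole, this forces $\mathbf d=(1,1,1,1,1)$. In all other cases $\Delta$ exists. Its general member is integral because $f$ still has simple roots. This proves (ii). ∎
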